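\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs, hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\title{The smallest non-smoothable curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a reduced complex curve singularity with $m$ branches and genus $g = \delta - m + 1$. We determine the pairs $(g,m)$ for which $X$ can fail to be smoothable. The main step is to show that $X$ is smoothable whenever $\delta \leq 12$. It follows that the moduli stack of integral curves of arithmetic genus $p$ is irreducible exactly when $p \leq 12$.

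To prove this, we describe $X$ by a flag of subspaces of functions on the exceptional divisor of its blowup. We then deform the flag until $X$ becomes one of a short list of singularities with smooth branches.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines the genera and numbers of branches of non-smoothable curve singularities, completing results of \cite{mumford}, \cite{pinkham}, \cite{buchweitz}, \cite{greuel}, \cite{stevens_canonical}, \cite{stevens_classification}, and \cite{bozlee}.

We work over $\C$. By a \emph{curve singularity} we mean a germ of a reduced analytic curve, or its local ring $(R, \mm)$. Writing $\ol{R}$ for the normalization, we attach to $R$
\begin{enumerate}
  \item its $\delta$-invariant $\delta(R) = \dim \ol{R}/R$,
  \item its number of branches $m$, and
  \item its \emph{genus} $g = \delta(R) - m + 1$.
\end{enumerate}
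The pair $(g,m)$ is the \emph{type} of $R$. We call $R$ \emph{smoothable} if it has a flat deformation with smooth general fiber.

Non-smoothable singularities are the reason that the moduli stack of all reduced curves has components besides the closure of $\mathcal{M}_g$. Mumford \cite{mumford} proved that they exist by a dimension count, and Pinkham \cite{pinkham} and Greuel \cite{greuel} found examples among unions of lines through a point. Buchweitz \cite{buchweitz} gave a unibranch example with $\delta = 16$. Stevens showed that ten general lines through the origin of $\C^6$ are not smoothable (see \cite{stevens_canonical}, \cite{stevens_nonsmoothable}). This singularity has type $(4,10)$ and $\delta = 13$.

Less is known in the positive direction. Stevens \cite[Lemma 4-4, Proposition 4-5]{stevens_classification} proved that all singularities of type $(g,m)$ are smoothable if $g \leq 2$, or if $g = 3$ and $m \leq 14$. Recently Bozlee \cite{bozlee} produced non-smoothable singularities of further types and charted the known results in the $(g,m)$-plane. He records the remaining region as open \cite[Figure 1]{bozlee}. In that chart, no type with $g \geq 4$ is known to force smoothability.

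Our main theorem decides every type.

\begin{theorem} \label{thm:main}
Let $g \geq 0$ and $m \geq 1$. There is a non-smoothable curve singularity of type $(g,m)$ if and only if
\begin{enumerate}
  \item $g = 3$ and $m \geq 15$, or
  \item $g \geq 4$ and $g + m \geq 14$.
\end{enumerate}
\end{theorem}

For $g \leq 3$ this is due to Pinkham and Stevens, and we will quote Stevens' smoothability result in that range. The examples for $g \geq 4$ are constructed in Section \ref{sec:examples}. Most of the work goes into the following statement.

\begin{theorem} \label{thm:twelve}
Every curve singularity with $\delta \leq 12$ is smoothable.
\end{theorem}

This locates the first genus in which Mumford's phenomenon occurs.

\begin{corollary} \label{cor:stack}
The moduli stack of integral projective complex curves of arithmetic genus $p$ is irreducible if and only if $p \leq 12$.
\end{corollary}

The proof does not classify singularities with $\delta \leq 12$. We compare $R$ with its blowup $B$ and filter $R$ by order of vanishing along the exceptional divisor $Z$. The graded pieces form a flag in $\OO_Z$ whose codimensions decrease \emph{strictly}, which would be false with $\ol{R}$ in place of $B$. The bound on $\delta$ then leaves only a few kinds of flag, and we deform each kind by hand.

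\subsection{Future directions}

It would be interesting to know whether the stack of integral curves of genus $13$ has exactly two components. The same method applies, but more flags occur. One may also ask for the least multiplicity of a non-smoothable curve singularity, which is at most $10$, and for the analogue of Theorem \ref{thm:main} in positive characteristic.

\section{Preliminaries on deformations of curves}

\subsection{Standard facts}

All deformations are flat and have as base a small disc with coordinate $s$. Statements about nearby fibers refer to all sufficiently small $s \neq 0$. A ring $B$ with $R \subseteq B \subseteq \ol{R}$ is a finite product of curve singularities, and $\delta(B)$ is the sum of their $\delta$-invariants. We write $\edim$ for embedding dimension. A finite scheme is \emph{curvilinear} if it has embedding dimension at most one at each point. For subspaces $U, V$ of an algebra, $UV$ is the span of the products.

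We use the following results. See \cite{greuel_survey} for background.

\begin{enumerate}[(F1)]
  \item In a deformation of $R$, the $\delta$-invariants of the points of a nearby fiber have sum at most $\delta(R)$ \cite{buchweitz_greuel}.
  \item If $R$ is not smoothable, each nearby fiber has a non-smoothable point. This follows from openness of versality.
  \item A Cohen--Macaulay germ of codimension two in $\C^n$ is cut out by the maximal minors of an $r \times (r+1)$ matrix, its \emph{Hilbert--Burch matrix}. Its embedded deformations are exactly those obtained by perturbing this matrix \cite{schaps}, \cite[Section 8]{hartshorne}.
  \item If $\edim R \leq 3$, or if $\edim R = 4$ and $R$ is Gorenstein, then $R$ is smoothable \cite{schaps}, \cite{waldi}. (One adds general constants to the Hilbert--Burch matrix, or to the skew matrix of \cite{buchsbaum_eisenbud}.)
  \item A reduced projective curve is smoothable if and only if its singularities are \cite[Section 29]{hartshorne}.
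\end{enumerate}

\subsection{Pinching}

We will build deformations as families of subalgebras, in the manner of \cite{mumford} and \cite{ishii}.

\begin{lemma} \label{lem:pinch}
Let $R \subseteq B \subseteq \ol{R}$, and let $\mathscr{B}$ be a deformation of $B$ with fibers $Y_s$. Let $\mathscr{J} \subseteq \mathscr{M} \subseteq \mathscr{B}$ be $\C\{s\}$-submodules such that
\begin{enumerate}
  \item $\mathscr{J}$ is an ideal, and $\mathscr{B}/\mathscr{J}$ and $\mathscr{B}/\mathscr{M}$ are finite and free over $\C\{s\}$;
  \item $\mathscr{M}$ is closed under multiplication and nilpotent modulo $\mathscr{J}$;
  \item the image of $\mathscr{M}$ in $B$ is $\mm$.
\end{enumerate}
Then $\C\{s\} \oplus \mathscr{M}$ is a deformation of $R$. Its fiber over $s$ is obtained from $Y_s$ by replacing the points of $T_s = V(\mathscr{J}) \cap Y_s$ with a single point, whose maximal ideal is the fiber of $\mathscr{M}$. The $\delta$-invariant of this point is
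\[
  \dim B/R + \sum_{y \in T_s} \delta(Y_s, y).
\]
\end{lemma}

\begin{proof}
Choose $\tau \in \mathscr{J}$ restricting to a non-zero-divisor of $B$. Then $\mathscr{B}$ is finite over $\C\{\tau, s\}$, and $\C\{s\} + \mathscr{M}$ is a $\C\{\tau,s\}$-subalgebra, hence an analytic algebra. As $1 \notin \mm$, the sum is direct and its cokernel in $\mathscr{B}$ is free of rank $\dim B/R$. So the subalgebra is flat and remains a subalgebra of the same colength on each fiber. It agrees with $\mathscr{B}$ away from $V(\mathscr{J})$, and by (2) it identifies all points of $T_s$.
\end{proof}

\subsection{Graded singularities}

For a subspace $V \subseteq \C^e$, set
\[
  R(V) = \C + tV + t^2\C\{t\}^e \subseteq \C\{t\}^e.
\]
Rescaling the coordinates of $\C^e$ does not change $R(V)$ up to isomorphism. The next lemma is Pinkham's construction of sweeping out the cone \cite{pinkham}.

\begin{lemma} \label{lem:sweep}
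Let $E$ be a connected reduced projective curve, and let $D$ be an ample divisor consisting of $e$ distinct smooth points, with $H^1(E, \OO_E(D)) = 0$. Let $V \subseteq \C^e$ be the space of polar coefficients of sections of $\OO_E(D)$. Then $R(V)$ has a deformation whose fibers over $s \neq 0$ are open in $E - D$, and each point of $E - D$ determines a section of it.
\end{lemma}

\begin{proof}
Let $s$ be the element $1$ in degree one of the ring $\bigoplus_{j \geq 0} H^0(E, \OO_E(jD))$. This ring is flat over $\C[s]$, with fiber $E - D$ over each $s \neq 0$. By the vanishing of $H^1$, its reduction modulo $s$ is $\C \oplus V \oplus \C^e \oplus \C^e \oplus \cdots$. Take the germ at the vertex. The sections are the closures of the $\C^*$-orbits.
\end{proof}

The link between these singularities and canonical curves is due to Stevens \cite{stevens_canonical}. We include a proof in the range we need.

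\begin{proposition} \label{prop:general}
Suppose $0 \leq c \leq e - 2$ and $e + c \leq 13$. If $V \subseteq \C^e$ is a general subspace of codimension $c$, then $R(V)$ is smoothable.
\end{proposition}

\begin{proof}
The hypotheses give $c \leq 5$. If $c = 0$, apply Lemma \ref{lem:sweep} to $\PP^1$. Otherwise the columns of a $c \times e$ matrix with kernel $V$ are $e$ general points of $\PP^{c-1}$. Suppose they are the canonical images of points $p_1, \ldots, p_e$ on a smooth curve $E$ of genus $c$. As they span $\PP^{c-1}$, the divisor $D = \sum p_i$ has $H^1(E, \OO_E(D)) = 0$. By the residue theorem, its space of polar coefficients is $V$ up to rescaling, so Lemma \ref{lem:sweep} smooths $R(V)$.

Such a curve clearly exists for $c = 1, 2$. For $c = 3, 4, 5$ we have $e \leq 10, 9, 8$ respectively. Take a smooth complete intersection of multidegree $(4)$, $(2,3)$, $(2,2,2)$ respectively. The forms of each defining degree restrict to a space of dimension at least $14, 9, 12$ on this curve, so $e$ general points of the curve impose independent conditions on them. The equations can therefore be perturbed to follow any small motion of the points. Thus the configurations lying on smooth canonical curves form a dense constructible set.
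\end{proof}

\subsection{Pliable singularities}

\begin{definition}
A curve singularity is \emph{pliable} if it has a deformation with a section along which the embedding dimension is constant and the $\delta$-invariant drops.
\end{definition}

We say that $V \subseteq \C^\mu$ is \emph{rational of degree $d$} if, after rescaling coordinates, it consists of the values of the polynomials of degree at most $d$ at $\mu$ distinct points $u_1, \ldots, u_\mu \in \C$.

\begin{lemma} \label{lem:pliable}
The following singularities are pliable:
\begin{enumerate}
  \item $R(V)$, where $V \subseteq \C^\mu$ is rational of degree $d \geq 1$ and $\mu \geq 2d + 1$;
  \item any curve singularity of embedding dimension $3$ and multiplicity $5$ with $\delta > 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $n = \mu - d \geq 2$. The ring $R(V)$ has $d + 1$ minimal generators in degree one, $\mu - 2d - 1$ in degree two, and no others. So $\edim R(V) = n$, while $\delta(R(V)) = \mu + n - 2$.

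Let $E$ consist of a copy $E_0$ of $\PP^1$ and $n$ further lines with coordinates $z_1, \ldots, z_n$. Join these $n$ lines at their origins as the coordinate axes of $\C^n$, and join $z_i = 1$ to $u_i \in E_0$ in a node. Let $D$ consist of the points $z_i = \infty$ and the points $u_{n+1}, \ldots, u_\mu \in E_0$. A section of $\OO_E(D)$ is given by a function $f = P(x)/\prod_{l > n}(x - u_l)$ on $E_0$ with $\deg P \leq d$, together with a constant $\kappa$. On the $i$th line it equals $\kappa + (f(u_i) - \kappa)z_i$. Hence $h^0(\OO_E(D)) = d + 2$. Since $E$ has arithmetic genus $n - 1$, it follows that $H^1(E, \OO_E(D)) = 0$. Subtracting a constant, we may take $\kappa = 0$, and then the polar coefficients are the $P(u_i)$ up to fixed nonzero factors. Now use Lemma \ref{lem:sweep} with the section given by the origin of the axes, where the embedding dimension is $n$ and $\delta = n - 1$.

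(2) Take a minimal $r \times (r+1)$ Hilbert--Burch matrix. If $r \geq 3$, a hyperplane section would have length at least $6$, so $r \leq 2$. If $r = 2$, add $s$ times a general matrix of linear forms. If $r = 1$, add $s$ times a general quadric to each of the two equations. The tangent cone of a nearby fiber at the origin consists of three or four lines in general position in $\C^3$. There the embedding dimension is $3$, and $\delta$ is $2$ or $4$.
\end{proof}

\section{Presentations}

Suppose $R \subseteq B \subseteq \ol{R}$ and $\mm B = tB$ is principal. Put $Z = \Spec B/tB$ and, for $j \geq 1$,
\[
  A_j = \{ f/t^j \bmod t \mid f \in R \cap t^jB \} \subseteq \OO_Z.
\]
Then $A_iA_j \subseteq A_{i+j}$.

\begin{definition}
The pair $(B,t)$ is a \emph{presentation} of $R$ if $A_1^i = \OO_Z$ for some $i$. In this case we write
\[
  e = \dim \OO_Z, \qquad c_j = e - \dim A_j, \qquad a = \dim A_1 = e - c_1.
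\]
\end{definition}

Presentations exist: choose $t \in \mm$ of least order on every branch, and let $B = R[\mm/t]$ be the blowup of $\mm$ (cf.\ \cite{lipman}). Multiplying $t$ by a unit $v$ multiplies $A_j$ by $v^{-j}$. Whenever convenient we use this to arrange that $t \in \mm$, so that $1 \in A_1$.

\begin{lemma} \label{lem:numerics}
Let $(B,t)$ be a presentation of $R$ with $t \in \mm$.
\begin{enumerate}
  \item If $c_j > 0$, then $A_j \subsetneq A_1A_j$, so $c_{j+1} < c_j$. If $c_j = 0$, then $t^jB \subseteq R$.
  \item $\delta(R) = \delta(B) + e - 1 + \sum_j c_j$.
  \item $\edim R \leq a + \sum_{j \geq 1} \dim (A_{j+1}/A_1A_j) \leq e \leq \delta(R) + 1$.
  \item Each local ring of $B$ has embedding dimension at most $a$. If $R$ is singular, then $a \geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A_1A_j = A_j$, then $A_j$ is an ideal containing $1$. Since $t^NB \subseteq R$ for large $N$, this gives (1). Filtering $B/R$ by the powers of $t$ gives (2). For (3), lift bases of $A_1$ and of the spaces $A_{j+1}/A_1A_j$ to $\mm$. The lifts generate $\mm$ modulo every $t^NB$, and $t^NB \subseteq \mm^2$ for large $N$. Finally, the algebra $B/tB$ is generated by $a - 1$ elements, and $a = 1$ forces $e = 1$.
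\end{proof}

The next lemma describes the flags that grow as slowly as possible. It is a simple case of the geometry of maximal growth in \cite{bgm}. We give a direct proof.

\begin{lemma} \label{lem:collinear}
Let $O$ be a finite $\C$-algebra generated by a subspace $A$ containing $1$. Suppose $\dim A^2 = \dim A + 1$ and $A^2 \neq O$. Then the largest ideal $\mathfrak{c}$ of $O$ contained in $A$ has codimension two in $A$.
\end{lemma}

\begin{proof}
The graded algebra $G = \bigoplus A^j/A^{j-1}$ is generated in degree one, with $G_2 = \C\epsilon$ and $G_3 \neq 0$. Write $xy = q(x,y)\epsilon$ for $x, y \in G_1$, and choose $u \in G_1$ with $u\epsilon \neq 0$. Associativity gives $q(x,y)u\epsilon = q(y,u)x\epsilon$, so $q$ has rank one.

Therefore $C = \{ y \in A \mid yA \subseteq A \}$ is a subalgebra of codimension one in $A$. It acts on $A/C$ by a character $\chi$, and $\mathfrak{c} = \ker \chi$ satisfies $\mathfrak{c}A \subseteq C$. As $O$ is finite over $C$, we can extend $\chi$ to a character of $O$. The extension kills $\mathfrak{c}A$, so $\mathfrak{c}A \subseteq \mathfrak{c}$ and $\mathfrak{c}$ is an ideal. The quotient $O/\mathfrak{c}$ has the form $\C[u]/(F)$ with $\deg F \geq 4$, and $A/\mathfrak{c} = \langle 1, u \rangle$ contains no nonzero ideal of it.
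\end{proof}

\section{Smoothing singularities with small \texorpdfstring{$\delta$}{delta}}

\subsection{Strategy}

Call a curve singularity \emph{minimal} if it is not smoothable and has the least $\delta$-invariant among non-smoothable curve singularities. By (F1) and (F2), minimal singularities have the following property.

\begin{enumerate}
  \item[(M)] In any deformation of a minimal singularity, each nearby fiber has exactly one singular point, and that point is again minimal.
\end{enumerate}

Throughout this section we suppose that $R$ is minimal with $\delta(R) \leq 12$, and we seek a contradiction. For every presentation of $R$, Lemma \ref{lem:numerics} gives
\begin{equation} \label{eq:budget}
  \delta(B) + e + c_1 + c_2 + \cdots \leq 13, \qquad e \geq c_1 + 2.
\end{equation}
Property (M) lets us replace $R$ by a nearby singularity as often as we like. We first show that $c_3 = 0$. We then deform until $Z$ is reduced, and finish using (F4), Proposition \ref{prop:general}, or the following test.

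\begin{lemma} \label{lem:test}
Let $R \subseteq B' \subseteq \ol{R}$, and let $\nn$ be the Jacobson radical of $B'$. If $\nn^2 \subseteq \mm$ and some local factor of $B'$ is pliable, then $R$ is not minimal.
\end{lemma}

\begin{proof}
Deform the pliable factor as in the definition and the other factors trivially. Let $\mathscr{N}$ be the ideal of the union of the sections. Since the embedding dimensions are constant, $\mathscr{N}/\mathscr{N}^2$ is free over $\C\{s\}$. Extend $\mm/\nn^2$ to a direct summand $\mathscr{M}/\mathscr{N}^2$, and apply Lemma \ref{lem:pinch} with $\mathscr{J} = \mathscr{N}^2$. The nearby fibers have a singular point with $\delta$-invariant less than $\delta(R)$, contrary to (M).
\end{proof}

\subsection{Reduction to two-step flags}

\begin{proposition} \label{prop:c3}
Every presentation of $R$ has $c_3 = 0$.
\end{proposition}

\begin{proof}
Suppose $c_3 > 0$, and take $t \in \mm$. By \eqref{eq:budget} and Lemma \ref{lem:numerics}(1), we have $c_4 = 0$, and $(e; c_1, c_2, c_3)$ is one of
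\[
  (5;3,2,1), \qquad (6;3,2,1), \qquad (6;4,2,1), \qquad (7;3,2,1).
\]
In the first three cases Lemma \ref{lem:numerics}(3) gives $\edim R \leq 3$, contrary to (F4).

In the last case $B = \ol{R}$, $t^4B \subseteq \mm$, and $A_j = A_1^j$. Lemma \ref{lem:collinear} gives a subscheme $Z_0 \subseteq Z$ of length $5$ and an element $y = tu \in \mm$ such that $\OO_{Z_0} = \C[u]/(F)$ and $A_j$ is the preimage of $\langle 1, u, \ldots, u^j \rangle$. We will split $Z_0$ off from $Z$.

Choose a linear functional $\Lambda$ on $tB$ that kills $\mm$ but not $t^3B$. On $t^3B$ it is induced by a functional $\lambda$ on $\OO_{Z_0}$ with kernel $\langle 1, u, u^2, u^3 \rangle$. The bilinear form $\lambda(vv')$ on $\OO_{Z_0}$ is nondegenerate. Consider the pairing
\[
  \mm \times tB/(\mm + t^3B) \to \C, \qquad (f,b) \mapsto \Lambda(fb).
\]
The second factor has dimension $c_1 + c_2 = 5$. The elements $t, y, t^2, ty, y^2$ define independent functionals on it, as one sees by testing first against $t^2B$ and then against $tB$. Hence
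\[
  \mm = \langle t, y, t^2, ty, y^2 \rangle \oplus J, \qquad J = \{ f \in \mm \mid \Lambda(ftB) = 0 \}.
\]

Let $f \in J$ and $z \in Z_0$. The functional $\Lambda$ kills $ftB_z$ but not $t^3B_z$. Since $B_z$ is a discrete valuation ring, $f \in t^2B_z$. So the image of $J$ in $A_1$ is supported at the points of $Z$ outside $Z_0$. That image has dimension at least $a - 2 = 2$. As $e = 7$, we conclude that $B = B_0 \times B_1$ with $B_0/tB_0 = \OO_{Z_0}$, and that $J$ surjects onto $tB_1/t^2B_1$. By nondegeneracy, the projection of $J$ to $B_0$ now lies in $t^3B_0$. It follows that
\begin{equation} \label{eq:split}
  t^4B_0 \times t^2B_1 = tJ + t^2J + t^4B \subseteq \mm.
\end{equation}

Let $\nn_0 = \langle t, y, t^2, ty, y^2 \rangle + t^3B_0 \subseteq B_0$. This is the sum of $t^3B_0$ and the projection of $\mm$. So $\nn = \nn_0 \times tB_1$ contains $\mm$, and $\nn^2 \subseteq \mm^2 + (t^4B_0 \times t^2B_1) \subseteq \mm$ by \eqref{eq:split}. The singularity $\C + \nn_0$ has a presentation with invariants $(5;3,2,0)$. Thus it has multiplicity $5$, $\delta$-invariant $9$, and embedding dimension at most $3$. It is not planar, since a plane curve of multiplicity $5$ has $\delta \geq 10$. By Lemma \ref{lem:pliable}(2) it is pliable, and Lemma \ref{lem:test} applies to $(\C + \nn_0) \times (\C + tB_1)$.
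\end{proof}

Now that $c_3 = 0$, deforming $R$ only requires deforming $Z$, $A_1$, and $A_2$.

\begin{lemma} \label{lem:spread}
Let $\mathscr{B}$ be a deformation of $B$. Extend $t$ to $\mathscr{B}$ and put $\mathscr{Z} = V(t)$. Suppose $A_1$ and $A_2$ extend to subbundles $\mathscr{A}_1, \mathscr{A}_2 \subseteq \OO_{\mathscr{Z}}$ with $\mathscr{A}_1^2 \subseteq \mathscr{A}_2$. Then for small $s \neq 0$, the germ $B_s$ of the fiber along $Z_s$ gives a presentation of a minimal singularity, whose flag is the fiber of $(\mathscr{A}_1, \mathscr{A}_2)$. Moreover $\delta(B_s) = \delta(B)$.
\end{lemma}

\begin{proof}
The space $\mm/t^3B$ has a basis of elements $tf_i$ and $t^2g_l$, where the $f_i$ and $g_l$ reduce to bases of $A_1$ and $A_2$. Extend the $f_i$ and $g_l$ to elements of $\mathscr{B}$ reducing to bases of $\mathscr{A}_1$ and $\mathscr{A}_2$. Let $\mathscr{M}$ be the sum of $\mathscr{J} = t^3\mathscr{B}$ and the $\C\{s\}$-span of the $tf_i$ and $t^2g_l$. It is closed under multiplication because $\mathscr{A}_1^2 \subseteq \mathscr{A}_2$, so Lemma \ref{lem:pinch} applies. The condition $A_1^i = \OO_Z$ is open, and the remaining claims follow from (M).
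\end{proof}

If $c_2 > 0$, then $\dim A_1^2 \geq a + 1$. If moreover $c_2 \geq 2$ and $\dim A_1^2 \geq a + 2$, then $a \geq 3$ and $c_1 \geq 4$, so \eqref{eq:budget} forces $(e; c_1, c_2) = (7;4,2)$. A presentation of $R$ is therefore of one of four kinds:
\begin{enumerate}[(I)]
  \item $c_2 = 0$;
  \item $c_2 \geq 1$ and $\dim A_1^2 = a + 1$;
  \item $c_2 = 1$ and $\dim A_1^2 \geq a + 2$;
  \item $(e; c_1, c_2) = (7;4,2)$, $A_2 = A_1^2$, and $B = \ol{R}$.
\end{enumerate}

\subsection{Smoothing the exceptional divisor}

In kinds (II) and (III), the flag is governed by a subscheme of $Z$.

\begin{definition}
The \emph{core} $Z_0 \subseteq Z$ is cut out by the largest ideal contained in $A_1$ in kind (II), and by the largest ideal contained in $A_2$ in kind (III). We write $\pi : \OO_Z \to \OO_{Z_0}$ for the restriction map, and set
\[
  V = \pi(A_1), \qquad k = \dim V, \qquad \rho = \dim \OO_{Z_0}.
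\]
\end{definition}

Since $V$ generates $\OO_{Z_0}$, the core has embedding dimension at most $k - 1$. In kind (II), Lemma \ref{lem:collinear} gives $V = \langle 1, u \rangle$, $A_1 = \pi^{-1}(V)$, and $\rho = c_1 + 2 \geq 4$. In kind (III), $A_2 = \ker(\lambda \circ \pi)$ for a functional $\lambda$ on $\OO_{Z_0}$. The form $\lambda(vv')$ is nondegenerate and $V$ is isotropic for it, so
\begin{equation} \label{eq:isotropic}
  2k \leq \rho \leq k + c_1.
\end{equation}

\begin{lemma} \label{lem:core}
Suppose the presentation is of kind (II) or (III), and let $\mathscr{Z}_0 \subseteq \Spec \mathscr{B}$ be a deformation of the pair $Z_0 \subseteq \Spec B$.
\begin{enumerate}
  \item For any extension of $t$ vanishing on $\mathscr{Z}_0$, there are subbundles as in Lemma \ref{lem:spread} for which the nearby presentations are of the same kind and have core $Z_{0,s}$.
  \item The $\delta$-invariants of a nearby fiber of $\mathscr{B}$ at the points of $Z_{0,s}$ have sum $\delta(B)$.
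\end{enumerate}
\end{lemma}

\begin{proof}
(1) In kind (II), extend $u$ and put $\mathscr{A}_1 = \pi^{-1}\langle 1, u \rangle$. Then $\mathscr{A}_1^2 = \pi^{-1}\langle 1, u, u^2 \rangle$ is a subbundle, and we extend $A_2$ to a subbundle containing it. In kind (III), extend $\lambda$ to $\OO_{\mathscr{Z}_0}$ and put $\mathscr{A}_2 = \ker(\lambda \circ \pi)$. A nondegenerate quadratic form over $\C\{s\}$ is isomorphic to a constant one, so $V$ extends to an isotropic subbundle. Extend $A_1$ inside the preimage of this subbundle.

(2) By flatness, $t$ has an extension in the ideal of $\mathscr{Z}_0$. Add to it $s$ times a general linear combination of generators of that ideal. The singular points of the fibers sweep out finitely many curves, and $t$ now vanishes identically only on those lying in $\mathscr{Z}_0$. So all singular points on $Z_s$ lie on $Z_{0,s}$, and the claim follows from (1) and Lemma \ref{lem:spread}.
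\end{proof}

The next proof uses three lemmas on deformations of pairs, which we defer to the appendix.

\begin{proposition} \label{prop:reduced}
If $R$ has a presentation of kind (I), (II), or (III), then some minimal singularity has a presentation of the same kind with $Z$ reduced.
\end{proposition}

\begin{proof}
In kind (I), deform $B$ trivially, replace $t$ by $t - s$, extend $A_1$ arbitrarily, and apply Lemma \ref{lem:spread}.

In the other two kinds, we claim that $B$ is smooth. Let $y$ be a singular point. Lemma \ref{lem:core}(2), applied to the trivial deformation, shows that $y \in Z_0$. Applied to the deformation in Lemma \ref{lem:space}, it shows that we cannot have
\begin{equation} \label{eq:small}
  \edim B_y \leq 3 \quad \text{and} \quad \edim \OO_{Z_0,y} \leq 2.
\end{equation}
If $a \leq 3$, then \eqref{eq:small} holds by Lemma \ref{lem:numerics}(4) and $k \leq a$. So $a \geq 4$, and \eqref{eq:budget} becomes
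\[
  1 \leq \delta(B) \leq 9 - 2c_1 - c_2.
\]

In kind (III) we have $c_1 \geq c_2 + 2 = 3$, so $c_1 = 3$ and $\delta(B) \leq 2$. Then $\edim B_y \leq 3$ by Lemma \ref{lem:numerics}(3), and $k \leq 3$ by \eqref{eq:isotropic}. This gives \eqref{eq:small} again.

In kind (II) we have $c_1 \geq 2$, so $\delta(B) \leq 4$. The core is curvilinear, so $\edim B_y \geq 4$. By Lemmas \ref{lem:toaxes} and \ref{lem:core}(1), we may replace $R$ by a minimal singularity for which $B_y$ is a union of at least four coordinate axes and the core has length one or two at $y$. Now Lemma \ref{lem:axes} contradicts Lemma \ref{lem:core}(2).

So $B$ is smooth, and $Z_0 \subseteq Z$ are divisors on it. Deform them to a nested pair of reduced divisors and apply Lemma \ref{lem:core}(1).
\end{proof}

\subsection{Singularities with smooth branches}

When $Z$ is reduced, $B = \C\{t\}^e$ and $\OO_Z = \C^e$. In this case Lemma \ref{lem:test} has the following consequence.

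\begin{lemma} \label{lem:rational}
Suppose $Z$ is reduced. Let $\pi : \C^e \to \C^\mu$ be a coordinate projection such that $V = \pi(A_1)$ is rational of degree $d \geq 1$, with $\mu \geq 2d + 1$ and $\pi^{-1}(V^2) \subseteq A_2$. Then $R$ is not minimal.
\end{lemma}

\begin{proof}
The ring $B' = R(V) \times \C\{t\}^{e - \mu}$ has Jacobson radical $\nn = t\pi^{-1}(V) + t^2B \supseteq \mm$, and $\nn^2 = t^2\pi^{-1}(V^2) + t^3B \subseteq \mm$. Apply Lemmas \ref{lem:pliable}(1) and \ref{lem:test}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twelve}]
We exclude the four kinds in turn. In the first three we may assume that $Z$ is reduced, by Proposition \ref{prop:reduced}.

\medskip

\emph{Kind (I).} Here $R = R(A_1)$. By Lemma \ref{lem:spread} we may take $A_1$ general. Then $R$ is smoothable by \eqref{eq:budget} and Proposition \ref{prop:general}.

\medskip

\emph{Kind (II).} The function $u$ separates the points of the core, so $V$ is rational of degree one. As $\pi^{-1}(V^2) = A_1^2 \subseteq A_2$, Lemma \ref{lem:rational} applies.

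\medskip

\emph{Kind (III).} We have $\pi^{-1}(V^2) \subseteq A_2$. Also $k \geq 2$, because $V$ generates $\C^\rho$ and $\rho \geq 2$. If $k = 2$, then Lemma \ref{lem:rational} applies with $d = 1$. Otherwise, \eqref{eq:budget} and \eqref{eq:isotropic} give $2\rho - k \leq e + c_1 \leq 12$, so
\[
  (k, \rho) = (3,6), \quad (3,7), \quad \text{or} \quad (4,8).
\]
In each case $V$ is a maximal isotropic subspace for a nondegenerate diagonal form on $\C^\rho$. By Lemma \ref{lem:spread}, we may take $V$ general in its component of the variety of such subspaces. Any two such forms differ by rescaling coordinates. The variety is irreducible for odd $\rho$, and for even $\rho$ a change of one sign exchanges its two components. So $V$ has every Zariski open property that is invariant under rescaling and holds in one example.

Suppose $(k,\rho) = (3,6)$. Then $V$ defines six points of $\PP^2$, which lie on a conic since $\dim V^2 \leq 5$. A rational subspace of degree two is an example with no three points collinear. So the points are distinct and the conic is smooth. This says that $V$ is rational of degree two, and Lemma \ref{lem:rational} applies.

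Suppose $(k,\rho) = (4,8)$. Then $e = 8$ and $A_1 = V$. A rational subspace of degree three is an example with $\dim V^2 = 7$. So $A_2 = A_1^2$, and $\edim R \leq 4$ by Lemma \ref{lem:numerics}. Since $A_2$ contains no nonzero ideal, the conductor of $R$ is $t^3B$. Its colength in $B$ is $24 = 2\delta(R)$, so $R$ is Gorenstein \cite[IV.11]{serre}. This contradicts (F4).

Suppose $(k,\rho) = (3,7)$. Then $c_1 \geq 4$ and $e \leq 8$. If $e = 7$, then $A_1 = V$. Seven general points of $\PP^2$ give an example with $\dim V^2 = 6$, so $A_2 = A_1^2$ and $\edim R \leq 3$, contrary to (F4). If $e = 8$, then $c_1 = 4$ and $A_1 = V \oplus \C\epsilon$, where $\epsilon$ is the idempotent of the eighth point. Choose $v \in \C^7$ orthogonal to $V$ with $\lambda(v^2) = 1$, and put
\[
  \mathscr{A}_1 = V \oplus \langle \epsilon + sv \rangle, \qquad \mathscr{A}_2 = \ker(\lambda \circ \pi - s^2\epsilon^*),
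\]
where $\epsilon^*$ is evaluation at the eighth point. Then $\mathscr{A}_1^2 \subseteq \mathscr{A}_2$, and Lemma \ref{lem:spread} leads to the case $(4,8)$.

\medskip

\emph{Kind (IV).} The space $A_1$ embeds $Z$ in $\PP^2$ as a curvilinear scheme of length $7$. It lies on a conic, since $\dim A_1^2 = 5$. Consider the pairs consisting of a curvilinear scheme of length $7$ and a conic containing it. They are locally cut out by $7$ equations in a smooth variety of dimension $14 + 5$, so each component has dimension at least $12$. The curvilinear schemes of length $\ell$ at a given point form a family of dimension $\ell - 1$. So those of length $7$ supported on a given conic form a family of dimension at most $7$, and the pairs with singular conic have dimension at most $11$. Hence $Z$ is a limit of reduced schemes lying on smooth conics.

Choose such a deformation $\mathscr{Z}$. Like any deformation of a curvilinear scheme, it is induced by a deformation of the divisor $t = 0$ on the smooth curve $B$. Let $\mathscr{A}_1$ be spanned by the linear forms. Then $\mathscr{A}_2 = \mathscr{A}_1^2$ has dimension $5$ on every fiber, so it is a subbundle. By Lemma \ref{lem:spread}, we may assume that $Z$ is reduced and $A_1$ is rational of degree two. Lemma \ref{lem:rational} applies with $\mu = 7$.
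\end{proof}

\section{Non-smoothable singularities of the remaining types} \label{sec:examples}

Our examples are subalgebras of the sort used by Mumford \cite{mumford}. We test them by counting products of differentials, which is Buchweitz's obstruction \cite{buchweitz}. Stevens applies this obstruction to unions of lines in \cite{stevens_nonsmoothable}. The point here is that the count is unchanged when branches are allowed to merge.

\begin{proposition} \label{prop:examples}
Suppose that $c = 4$ and $e \geq 10$, or that $c = 3$ and $e \geq 15$. For each $1 \leq m \leq e$, there is an integral rational curve of arithmetic genus $e + c - 1$ whose only singular point has $m$ branches and is not smoothable.
\end{proposition}

\begin{proof}
Put $r = 2$ if $c = 4$ and $r = 4$ if $c = 3$. In both cases
\[
  N := \binom{c + r - 1}{r} = (2r - 1)(c - 1) + 1 \leq e.
\]
Let $W$ be spanned by the first $c$ of the polynomials $1, x, x^5, x^{25}$, so that $\dim W^r = N$. Write $e = e_1 + \cdots + e_m$ with $e_i \geq 1$, and let $h = \prod (x - x_i)^{e_i}$ for general points $x_i$. In characteristic zero, an $n$-dimensional space of polynomials has vanishing orders $0, \ldots, n - 1$ at a general point. Imposing the points one at a time, we see that $W^r$ injects into $\C[x]/(h)$.

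Regard $W$ as a subspace of $\C[x]/(h)$. Let $V$ be its orthogonal complement for the perfect pairing $\sum_i \Res_{x_i}(vw \, dx/h)$. Form a curve $C$ from $\PP^1$ by replacing $x_1, \ldots, x_m$ with one point having local ring $\C + hV + h^2\OO$, where $\OO$ is the semilocal ring of $\PP^1$ at the $x_i$. This point has $m$ branches, and $C$ has arithmetic genus $p = e + c - 1$.

By Rosenlicht's description of the dualizing sheaf \cite[IV.9]{serre}, $H^0(C, \omega_C)$ contains the forms
\[
  \frac{P \, dx}{h} \quad (\deg P \leq e - 2), \qquad \frac{w \, dx}{h^2} \quad (w \in W),
\]
where $w$ is represented by a polynomial of degree less than $e$. Consider products of $r$ such forms, $i$ of which are of the second sort. They have denominator $h^{r+i}$. For $i = 0$ they span a space of dimension $r(e - 2) + 1$. For $0 < i < r$ their numerators span $\C[x]/(h)$, because $1, x \in W$. For $i = r$ their numerators span an $N$-dimensional subspace of $\C[x]/(h)$. Filtering by pole order, we find that the products span a space of dimension at least
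\[
  r(e - 2) + 1 + (r - 1)e + N = (2r - 1)(p - 1) + 1.
\]

If the singular point were smoothable, then $C$ would be too, by (F5). In a smoothing, $h^0(\omega)$ is constant, so all sections of $\omega_C$ extend. Products that are independent on the smooth locus of $C$ stay independent on nearby fibers. But a smooth curve of genus $p$ has $h^0(\omega^{\otimes r}) = (2r - 1)(p - 1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The singularity in Proposition \ref{prop:examples} has genus $e + c - m$. In case (1), take $c = 3$ and $e = m$. In case (2), take $c = 4$ and $e = g + m - 4$, which is at least $\max(m, 10)$.

Suppose neither case holds. If $g \geq 4$, then $\delta = g + m - 1 \leq 12$, and Theorem \ref{thm:twelve} applies. Otherwise $g \leq 2$, or $g = 3$ and $m \leq 14$. These singularities are smoothable by \cite[Lemma 4-4, Proposition 4-5]{stevens_classification}.
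\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stack}]
The smooth curves form an irreducible open substack. Every singular point of an integral curve of arithmetic genus $p$ has $\delta \leq p$. So this substack is dense for $p \leq 12$, by Theorem \ref{thm:twelve} and (F5). For $p \geq 13$ it is not dense, by Proposition \ref{prop:examples} with $c = 4$ and $e = p - 3$.
\end{proof}

\section{Appendix: Deforming a curve together with a finite subscheme}

Here we prove the lemmas used in Proposition \ref{prop:reduced}. Let $Y$ be a curve singularity with maximal ideal $\mm_Y$, and let $T \subseteq Y$ be a nonempty finite subscheme with ideal $I$.

\begin{lemma} \label{lem:space}
If $\edim Y \leq 3$ and $\edim T \leq 2$, then the pair has a deformation in which $Y_s$ is smooth at the points of $T_s$.
\end{lemma}

\begin{proof}
Choose a non-zero-divisor $h \in I$, with $h \notin \mm_Y^2$ if $\edim Y = 3$. We can embed $Y$ in $\C^3$ with coordinates $(x, y, h)$. Let $\Phi(x,y,h)$ be a Hilbert--Burch matrix of $Y$. Then $T' = Y \cap \{h = 0\}$ is a finite subscheme of the plane containing $T$, with Hilbert--Burch matrix $\Phi(x,y,0)$.

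The Hilbert scheme of nested pairs of finite subschemes of $\PP^2$ with given lengths is irreducible, by \cite{grs} (or by \cite{fogarty} if the lengths agree). So $T \subseteq T'$ deforms to a pair $T_s \subseteq T'_s$ of reduced schemes. By (F3), $T'_s$ is defined by a matrix $\Psi(x,y,s)$ extending $\Phi(x,y,0)$. The matrix
\[
  \Phi(x,y,h) - \Phi(x,y,0) + \Psi(x,y,s)
\]
defines a deformation of $Y$ on which $h$ cuts out $T'_s$. A curve is smooth along a reduced Cartier divisor.
\end{proof}

\begin{lemma} \label{lem:toaxes}
Suppose $\edim Y \geq 4$, $\delta(Y) \leq 4$, and $T$ is curvilinear. Then the pair has a deformation in which, at some point, $Y_s$ is a union of at least four coordinate axes and $T_s$ has length one or two.
\end{lemma}

\begin{proof}
Take a presentation $(B', \tau)$ of $Y$, with invariants $e'$ and $c'_j$. Lemma \ref{lem:numerics} gives $e' \geq 4$. If $c'_1 > 0$, it also gives $(e'; c'_1, c'_2) = (4;1,0)$ and then $\edim Y \leq 3$. So $c'_1 = 0$ and $\mm_Y = \tau B'$. Choosing $\tau \in \mm_Y$ general, we may assume that it generates the maximal ideal of $\OO_T$.

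Let $\mathfrak{p} = \{ f \in \mm_Y \mid \tau f \in I \}$. Then $\mm_Y\mathfrak{p} \subseteq I \subseteq \mathfrak{p}$. For $b \in B'$ and $f \in \mathfrak{p}$ we have $\tau(bf) = (\tau b)f \in I$, so $\mathfrak{p}$ is an ideal of $B'$. Thus $\mathfrak{p} = \tau\mathfrak{b}$ and $I = \tau\mathfrak{h}$, where $\mathfrak{b}$ is an ideal of finite colength in $B'$ and
\[
  \tau\mathfrak{b} \subseteq \mathfrak{h} \subseteq \mathfrak{b}, \qquad \dim \mathfrak{b}/\mathfrak{h} \leq 1.
\]

Let $\mathscr{B}'$ be the trivial deformation of $B'$, and put $\sigma = \tau - s$. By Lemma \ref{lem:pinch}, $\C\{s\} \oplus \sigma\mathscr{B}'$ is a deformation of $Y$. The $\C\{s\}$-module $\mathfrak{b}\mathscr{B}'/\sigma\mathfrak{b}\mathscr{B}'$ is finite and free, with special fiber $\mathfrak{b}/\tau\mathfrak{b}$. Extend $\mathfrak{h}/\tau\mathfrak{b}$ to a direct summand, and let $\mathscr{H} \subseteq \mathfrak{b}\mathscr{B}'$ be its preimage. Then $\sigma\mathscr{H}$ is an ideal of $\C\{s\} \oplus \sigma\mathscr{B}'$. The quotient is the free module $\C\{s\} \oplus \mathscr{B}'/\mathscr{H}$, so we have a deformation of $T$.

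For $s \neq 0$, the function $\sigma$ has $e'$ simple zeros, all at smooth points outside $V(\mathfrak{b})$. They are joined to form the origin of $e'$ coordinate axes. At that point $T_s$ has length $1 + \dim \mathfrak{b}/\mathfrak{h}$.
\end{proof}

\begin{lemma} \label{lem:axes}
Suppose $Y$ is the union of the coordinate axes of $\C^n$ with $n \geq 2$, and $T$ has length at most two. Then $Y$ has a deformation, all of whose fibers contain $T$, in which the $\delta$-invariant at the origin drops.
\end{lemma}

\begin{proof}
The scheme $T$ lies in the length two subscheme defined by a tangent vector $\xi$, and we may assume $\xi_1 \neq 0$. Keep the last $n - 2$ axes, and replace the first two by the conic
\[
  x_1x_2 = s(\xi_2x_1 - \xi_1x_2)
\]
in their plane. This family is flat, being a union of flat families along a section. For $s \neq 0$ the conic is smooth at the origin, with tangent vector $(\xi_1, \xi_2)$. So the tangent space of $Y_s$ contains $\xi$, and the $\delta$-invariant at the origin falls from $n - 1$ to $n - 2$.
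\end{proof}

\end{document}
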